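# ON THE PERIODS OF VARIETIES WITH $h^{2,0}=1$ AND HODGE CLASSES WITH TOTALLY REAL COEFFICIENTS

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $X$ be a variety over $\bar{\mathbb Q}$ with $h^{2,0}=1$ whose Hodge structure moves in a family. We prove that every linear relation with totally real algebraic coefficients between the periods of its $2$-form comes from divisors and Hodge endomorphisms. As applications of a more general theorem, we obtain a Gelfond–Schneider theorem with totally real coefficients for the $j$-function, and we answer a question of Katz on the transcendence of $G_2^*$.

## Introduction

**0.1.** Let $X$ be a non-singular projective variety over $\bar{\mathbb Q}\subset\mathbb C$ with $H^{2,0}(X)=\mathbb C\omega$. By the Lefschetz theorem, the rational linear relations between the periods of $\omega$ are accounted for by divisors. Moonen [Mo] proved the $\ell$-adic counterpart, together with the Mumford–Tate conjecture in degree $2$, when the Hodge structure of $X$ moves in a family.

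We study a third cycle conjecture for the same varieties. Grothendieck's period conjecture predicts that allowing *algebraic* coefficients produces no new relations, except those due to endomorphisms. We prove this for coefficients in the field $\mathbb Q^{\rm tr}$ of all totally real algebraic numbers.

Let $T_X\subset H_2(X,\mathbb Q)$ be the annihilator of the divisor classes. Its Hodge endomorphisms form a field $E$, by [Za]. We embed $E$ in $\mathbb C$ by the rule $\int_{e\gamma}\omega=e\int_\gamma\omega$.

**Main Theorem.** *Assume that $X_{\mathbb C}$ is a fibre of a smooth projective family over a connected non-singular base whose variation of Hodge structure in degree $2$ is not isotrivial. If $\gamma_1,\dots,\gamma_m\in T_X$ are linearly independent over $E$, then $\int_{\gamma_1}\omega,\dots,\int_{\gamma_m}\omega$ are linearly independent over $E\cdot\mathbb Q^{\rm tr}$.*

This applies to all K3 surfaces over $\bar{\mathbb Q}$. It follows from Theorem 1.2, in which $\omega$ is replaced by an arbitrary de Rham class.

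**0.2.** Theorem 1.2 has concrete consequences already for products of two elliptic curves. Suppose that $j(\tau)$ is algebraic and that $\tau$ is not imaginary quadratic. We show that $j(\sqrt2\,\tau)$ and $j(\tau+\sqrt2)$ are transcendental. We also show that $j$ takes no algebraic value on the line $\operatorname{Re}\tau=\sqrt2$. Further, an algebraic point without complex multiplication on a Hilbert modular variety is determined by any one of its period coordinates. Finally, $G_2^*$ is transcendental at every non-CM lattice with algebraic invariants, as asked by Katz (see [Wa], Section 3).

**0.3.** Linear relations between periods of $1$-forms are governed by Wüstholz's theorem; see [HW]. Through half-twists this covers the case where $E$ is a CM field. In general, the periods of $\omega$ are *quadratic* in those of the Kuga–Satake variety. Tretkoff [Tr] showed that a K3 surface over $\bar{\mathbb Q}$ has complex multiplication if all ratios of its periods are algebraic. Bost and Charles [BC], and Kreutz, Shen and Vial [KSV], treated Betti classes all of whose de Rham coordinates are algebraic. These results start from a full system of relations, whereas we exclude a single one.

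We do not reach arbitrary algebraic coefficients, because our coefficient field must be the base field of a Shimura variety. Nor do we remove Moonen's hypothesis on moduli.

**0.4.** We sketch the proof. Let $V$ be a Hodge structure of K3 type over a totally real field $F$, and suppose that a de Rham class $\eta$ is orthogonal to $v\in V$. We add to $V$ a positive definite space $L$ of Hodge classes, of very large dimension. The Hecke translates of the resulting point on the Shimura variety of $V\oplus L$ are algebraic, and each carries a copy of $\eta$.

The group $\operatorname{Spin}(Fv\oplus L)$ fixes $\eta$. It therefore moves each translate along a sphere on which $\eta$ is flat. When $L$ is large, the circle method shows that this sphere contains many translates of *lower* level. Suppose that a modular form, depending polynomially on a de Rham class, vanishes to high order in the flat directions at those. It is then very small at the given translate. The same holds at many Galois conjugates, so it vanishes there.

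Each such step raises the level only in the direction of $v$. However, the Galois conjugates of $v$ span the Hodge structure generated by $v$. This is where the circle of ideas around the Tate conjecture enters. It allows us to raise the level in a direction which is not orthogonal to $\eta$, and that gives a contradiction.

**0.5.** The extrapolation is in the style of Baker. Hecke translates were used as auxiliary points in [BDGP]. Adding Hodge classes to $V$ is a device from [A1] and [Mo], akin to Zarhin's trick for K3 surfaces [Ch]. The idea of confining Galois orbits to analytic loci was suggested to us by [XY].

**0.6.** Section 1 states the general result. Sections 2 and 3 supply a Schwarz lemma and two counts of lattice points. Sections 4 and 5 treat Hecke translates and the values of modular forms at them. The proof is assembled in Section 6, and Section 7 contains the applications.

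**0.7.** *Notation and conventions.* (a) Throughout, $F$ is a totally real field of degree $d$, with ring of integers $\mathcal O$ and different $\mathfrak d$. We fix a prime $\ell$. A subscript $\ell$ denotes the tensor product with $\mathbb Z_\ell$.

(b) A quadratic form $q$ has bilinear form $b$, with $b(x,x)=2q(x)$. Lattices in quadratic spaces are $\mathcal O$-lattices or $\mathcal O_\ell$-lattices, and $\Lambda^\vee$ is the dual for $b$. In a totally positive space we put $|x|=\max_\sigma\sigma(q(x))^{1/2}$. We write $\min(\Lambda)$ for the least length of a non-zero vector of $\Lambda$.

(c) The letter $Y$ denotes a power of $\ell$ that tends to infinity. Implied constants, and positive constants called $c$ or $C$, may depend on everything fixed before $Y$.

## 1. The Kuga–Satake construction and the general result

**1.1.** A *Hodge structure of K3 type over $F$* is a quadratic space $(V,q)$ over $F$, of signature $(r-2,2)$ at every real place, with an oriented negative plane at every real place. These planes have type $(1,-1)+(-1,1)$, and their orthogonal complements have type $(0,0)$.

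As in [D1], left multiplication by the volume elements of the planes defines a complex structure on $C(V)\otimes_{\mathbb Q}\mathbb R$, where $C(V)$ is the Clifford algebra over $F$. It has a $\operatorname{Spin}(V)$-invariant polarization $\operatorname{Tr}_{C(V)/\mathbb Q}(a e_1e_2x^*y)$. Here $*$ is the reversal, $e_1,e_2$ are orthogonal and totally negative, and $a\in F$ has suitable signs. We obtain an abelian variety $A_V$, up to isogeny, with $H_1(A_V,\mathbb Q)=C(V)$. Left multiplication embeds $V$ as a sub-Hodge structure in $\operatorname{End}H_1(A_V,\mathbb Q)$.

We call $V$ *arithmetic* if $A_V$ is defined over $\bar{\mathbb Q}$. By [D2], the intersection $V_{\rm dR}$ of $V\otimes_{\mathbb Q}\mathbb C$ with $\operatorname{End}H_1^{\rm dR}(A_V/\bar{\mathbb Q})$ is then a $\bar{\mathbb Q}$-form of $V\otimes_{\mathbb Q}\mathbb C$. For $\lambda\colon F\to\mathbb R$, let $V_{{\rm dR},\lambda}$ be its component in $V\otimes_{F,\lambda}\mathbb C$. The line of type $(1,-1)$ in this component is defined over $\bar{\mathbb Q}$, being a step of the Hodge filtration.

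**1.2 Theorem.** *Let $V$ be arithmetic, let $\eta\in V_{{\rm dR},\lambda}$ and $v\in V$, and let $V'\subset V$ be the smallest $F$-stable sub-Hodge structure containing $v$.*

(i) *If $b(\eta,v)=0$, then $b(\eta,V')=0$.*

(ii) *If $V'$ has no non-zero Hodge classes and $b(\eta,v)\in\bar{\mathbb Q}$, then $b(\eta,V')=0$.*

**1.3.** It suffices to prove (i) when $q(v)$ is totally positive. Indeed, replace $V$ by $V\oplus Fe_0$ and $v$ by $v+e_0$, where $e_0$ is a Hodge class of large positive norm. This replaces $A_V$ by $A_V^2$. The new $V'$ projects onto the old one, which gives (i). In case (ii) the new $V'$ is $V'\oplus Fe_0$, and we apply (i) to $\eta-b(\eta,v)\,e_0/\lambda(b(e_0,e_0))$.

Until the end of Section 6 we assume, for a contradiction, that $q(v)$ is totally positive, that $b(\eta,v)=0$, and that $b(\eta,v')\ne0$ for some $v'\in V'$. After adding a large multiple of $v$ to $v'$, we may assume that $q(v')$ is totally positive too.

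**1.4.** Let $k\ge r+5$ be an integer with $k+r\equiv4\pmod 8$; it will be chosen in 6.1. Take an even unimodular $\mathbb Z$-lattice of signature $(k+r-2,2)$. Let $W_{\mathcal O}$ and $W$ be its tensor products with $\mathcal O$ and $F$. By Hasse–Minkowski we can write $W=V\oplus L$, with $L$ totally positive of dimension $k$. We give $L$ type $(0,0)$, and we scale $v$ and $v'$ into $W_{\mathcal O}$. Put
$$G=\operatorname{Res}_{F/\mathbb Q}\operatorname{Spin}(W),\qquad Z=\operatorname{Res}_{F/\mathbb Q}\operatorname{Spin}(L),\qquad H=C(W).$$
Choose a $G$-invariant polarization $\psi$ on $H$ and a self-dual $\mathbb Z$-lattice $H_{\mathbb Z}$. These define a principally polarized abelian variety $A$, isogenous to a power of $A_V$.

Choose a number field $K\subset\bar{\mathbb Q}$ over which $A$, its endomorphisms and $\eta$ are defined. We take $K$ so large that $A$ is semistable and the Zariski closure $G_\ell$ of the image of $\rho\colon\operatorname{Gal}(\bar{\mathbb Q}/K)\to\operatorname{GL}(H_\ell)$ is connected. By [D2], $G_\ell$ lies in the Mumford–Tate group. Hence $\rho$ takes values in $\operatorname{GSpin}(V)(F_\ell)$, and it acts trivially on $L_\ell$. Enlarging $K$, we assume that it preserves $W_{\mathcal O,\ell}$.

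**1.5 Lemma.** *There are Galois conjugates $v_1,\dots,v_s$ of $v$ that form an $F_\ell$-basis of $V'_\ell$.*

*Proof.* We follow [Mo], 5.8–5.10. Extend scalars by some $F_\ell\to\bar{\mathbb Q}_\ell$, and let $\beta$ be an isometry of $V$ commuting with $G_\ell$. Extend it by an isometry of $L$ to an element of $\operatorname{SO}(W)$, and lift this to $\operatorname{Spin}(W)$. The lift commutes with $G_\ell$ up to sign, hence exactly, as $G_\ell$ is connected. By Faltings [Fa], it commutes with the Mumford–Tate group.

Again by [Fa], $G_\ell$ is reductive. So $\operatorname{End}_{G_\ell}(V)$ is a semisimple algebra with involution, and it is generated by its isometries ([Mo], Lemma 5.9). Every Galois-stable $F_\ell$-submodule of $V_\ell$ is therefore stable under the Mumford–Tate group. It follows that the conjugates of $v$ span $V'_\ell$.

At each prime above $\ell$, the tuples in $G_\ell^s$ that carry $v$ to a basis now form a non-empty open set. These sets have a common point in the Zariski dense image of Galois. ∎

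## 2. A Schwarz lemma

**2.1 Lemma.** *Let $\Phi$ be holomorphic on the polydisc $\{|z_i|<10\}\subset\mathbb C^n$, with $|\Phi|\le1$. Let $\delta\le1/4$. Suppose that at least half of the cube $I=[-1,1]^n$, in measure, lies within Euclidean distance $\delta$ of a zero of $\Phi$ of order at least $t$. Then $\log|\Phi|\le-ct/\delta$ on $\{|z_i|\le1\}$, where $c>0$ depends only on $n$.*

*Proof.* Assume $\Phi\neq0$. Give $I$ total mass $1$ and put $\mathcal E=-\int_I\log|\Phi|$. Let $m(x)$ be the mean of $\log|\Phi|$ over the torus with centre $x$ and all radii $4\delta$. We claim that
$$\sup_{|z_i|\le1}\log|\Phi|\le-c\,\mathcal E,\qquad \int_I\bigl(m-\log|\Phi|\bigr)\le C\delta\,\mathcal E.\tag{2.1.1}$$

First let $n=1$, and put $a=-\sup_{|z|\le1}\log|\Phi|$, so that $a\le\mathcal E$. Divide $\Phi$ by the Blaschke factors of its zeros in $|z|\le3$. Each factor has modulus less than $1/2$ on the unit disc, so there are $O(a)$ of them. By Harnack's inequality, the logarithm of the modulus of the quotient is $O(a)$ on the unit disc. Hence $\mathcal E\ll a$, which is the first inequality. The second follows from Jensen's formula, since each zero $z_0$ contributes $\int_I\log^+(4\delta/|x-z_0|)\ll\delta$.

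For general $n$, the first inequality follows by treating the variables one after another. For the second, let $m_i$ be the mean over the circles in the first $i$ variables. Then $m_i\ge\log|\Phi|$, and the case $n=1$ gives
$$\int_I(m_i-m_{i-1})\le-C\delta\int_Im_{i-1}\le C\delta\mathcal E.$$
Summing over $i$ proves the claim.

Now let $x$ be within $\delta$ of a zero of order at least $t$. By Lelong's inequality, the divisor of $\Phi$ has volume $\gg tR^{2n-2}$ in the ball of radius $R$ about $x$, for $2\delta\le R\le4\delta$. By the Lelong–Jensen formula, the mean of $\log|\Phi|$ over the sphere of radius $4\delta$ about $x$ is at least $\log|\Phi(x)|+ct$. This mean is an average of means over tori with radii at most $4\delta$, so it is at most $m(x)$. Thus $t\ll\delta\mathcal E$, and (2.1.1) gives the lemma. ∎

## 3. Lattice points on spheres

**3.1.** Fix positive integers $B$ and $m_0$. In this section $\Lambda$ is a totally positive lattice of fixed rank $n$ such that:

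- $q(\Lambda)\subset\mathcal O$;
- $\Lambda^\vee/\Lambda$ has order at most $Y^B$ and is generated by $r+1$ elements;
- $\min(\Lambda^\vee)\ge Y^{-2}$.

Let $Y\le N\le Y^B$. All estimates are uniform in $\Lambda$ and $N$. What matters is that the exponents $3dB$ and $7dB$ below do not depend on $n$.

**3.2 Proposition.** *There is an integer $\kappa\geq1$, depending only on $d$, such that the following holds if $n$ is large in terms of $F$, $r$ and $B$. Let $m\in F$ satisfy $\sigma(m)\asymp N^2$ for all $\sigma$, and let $\mu\in\Lambda^\vee$ satisfy*
$$q(\mu)\equiv m\pmod{m_0\mathcal O},\qquad b(\mu,\Lambda)+m_0\mathcal O=\mathcal O.$$
*Suppose that $\delta\le Y^{-1}$ and $N\delta^{d+2}\ge Y^\kappa$. Then, for every $y_0\in\Lambda\otimes_{\mathbb Z}\mathbb R$ with $q(y_0)=m$,*
$$\#\{y\in\mu+m_0\Lambda:\ q(y)=m,\ |y-y_0|\le\delta N\}\ \ge\ Y^{-3dB}(\delta N)^{nd}.$$

*Proof.* Put $R=\delta N$ and $\phi(y)=(q(y)-m)/m_0$. Then $\phi$ takes values in $\mathcal O$ on $\mu+m_0\Lambda$. In orthonormal coordinates, fix a smooth function $0\le\chi\le1$ that is supported in $|y|\le1$ and equal to $1$ on $|y|\le1/2$. With $\mathbf e(\alpha)=\exp(2\pi i\operatorname{Tr}\alpha)$, put
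$$S(\alpha)=\sum_{y\in\mu+m_0\Lambda}\chi\Bigl(\frac{y-y_0}R\Bigr)\,\mathbf e(\alpha\phi(y)),\qquad S_0=\frac{R^{nd}}{\operatorname{covol}(m_0\Lambda)}\gg R^{nd}Y^{-B/2}.$$
It suffices to show that the mean of $S$ over $(F\otimes\mathbb R)/\mathfrak d^{-1}$ is $\gg S_0(RN)^{-d}$. By transference, $\Lambda$ has a $\mathbb Z$-basis of vectors of length $\ll Y^2$.

Let $Y_1=Y^{\kappa_1}$, with $\kappa_1$ large in terms of $d$. The major arcs consist of the $\alpha=a+\theta$ where $a\in F/\mathfrak d^{-1}$ has order at most $Y_1$ and $|\theta|\le Y_1R^{-2}$. They are disjoint if $\kappa$ is large.

*Minor arcs.* Put $p=2dB+1$. For large $n$, Minkowski's theorem applied to successive orthogonal complements gives mutually orthogonal non-zero vectors $e_1,\dots,e_p\in m_0\Lambda$ of length at most $Y$. Indeed, these complements have covolume $\ll Y^{B+pd}$. Fix $\omega_1,\dots,\omega_d\in\mathcal O$ whose squares form a $\mathbb Q$-basis of $F$.

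Let $u=\omega_je_i$ and $h_u=2R/|u|+1$. Consider quadratic Weyl sums of length at most $h_u$ with leading coefficient $\operatorname{Tr}(\alpha q(u)/m_0)$. By Weyl's inequality ([GT], Proposition 4.3), there are two possibilities. Either all these sums have modulus at most $h_u/Y$, or the leading coefficient is within $Y^{C_0}R^{-2}$ of a rational number with denominator at most $Y^{C_0}$. Here $C_0$ is absolute.

Suppose that, for some $i$, the second possibility holds for all $j$. Solve for $\alpha q(e_i)$ and divide by $q(e_i)$, which is a non-zero algebraic integer with conjugates at most $Y^2$. We find that $\alpha$ lies on a major arc.

On the minor arcs we can therefore choose $u_i=\omega_{j(i)}e_i$ for which the first possibility holds, for each $i$. Split $S(\alpha)$ into cosets of $\sum\mathbb Zu_i$. By orthogonality and partial summation, each coset contributes $\ll\prod(h_{u_i}/Y)$. A contributing coset has $\gg\prod h_{u_i}$ points within $O(R)$ of $y_0$, and there are $O(S_0)$ such points in all. Hence $S(\alpha)\ll S_0Y^{-p}=o(S_0(RN)^{-d})$.

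*Major arcs.* Let $a$ have order $h$. Split the sum into classes modulo $hm_0\Lambda$, and compare each part with an integral. The cells have diameter $\ll Y_1Y^2$, and the integrand has gradient $\ll Y_1NR^{-2}$. Thus
$$S(a+\theta)=S_0\Bigl(\mathcal G(a)\,\mathcal I(\theta)+O(Y_1^2Y^2NR^{-2})\Bigr),\qquad \mathcal I(\theta)=\int\chi(u)\,\mathbf e\bigl(\theta\phi(y_0+Ru)\bigr)\,du,$$
where $\mathcal G(a)$ is the mean of $\mathbf e(a\phi)$ on $\mu+m_0\Lambda$. The major arcs have measure $\ll Y_1^{2d+1}R^{-2d}$. The error term therefore contributes
$$\ll S_0(RN)^{-d}\cdot Y_1^{2d+3}Y^2/(N\delta^{d+2}),$$
which is negligible for $\kappa=(2d+3)\kappa_1+3$.

We have $m_0\phi(y_0+Ru)=RN\bigl(b(y_0/N,u)+\delta q(u)\bigr)$. The expression in brackets vanishes at $0$. On the unit ball it is uniformly a submersion, with bounded derivatives. Hence $\mathcal I(\theta)$ decays rapidly in $RN|\theta|$. By Fourier inversion, its integral over $|\theta|\le Y_1R^{-2}$ is $\asymp(RN)^{-d}$.

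It remains to show that $\sum_{a\ne0}|\mathcal G(a)|\le1/2$. Let $\mathfrak b\subset\mathcal O$ be the annihilator of $a$, and write
$$\phi(\mu+m_0u)=\phi(\mu)+b(\mu,u)+m_0q(u).$$
If a prime $\mathfrak p$ divides both $\mathfrak b$ and $m_0$, translating $u$ by $\mathfrak b\mathfrak p^{-1}\Lambda$ shows that $\mathcal G(a)=0$. Otherwise, squaring gives
$$|\mathcal G(a)|^2\le[\Lambda:\Lambda\cap\mathfrak b\Lambda^\vee]^{-1}\le \operatorname{Nm}(\mathfrak b)^{r+1-n}.$$
At most $\operatorname{Nm}(\mathfrak b)$ elements have annihilator $\mathfrak b$. The sum is thus at most $\zeta_F\bigl((n-r-3)/2\bigr)-1$, which tends to $0$ as $n$ grows. ∎

**3.3 Lemma.** *Let $0<\varepsilon\le1$ and $Y^{-1}\le\beta\le1$, and suppose that $\min(\Lambda^\vee)\gg\beta$. Then at most $Y^{7dB}(NY^{-\varepsilon})^{nd}$ non-zero vectors $y\in\Lambda^\vee$ with $|y|\ll N$ satisfy*
$$\min\bigl((\Lambda\cap y^\perp)^\vee\bigr)<\beta Y^{-\varepsilon}.$$

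*Proof.* The lattice $(\Lambda\cap y^\perp)^\vee$ is the projection of $\Lambda^\vee$ to $y^\perp$. So such a $y$ lies in a lattice $\mathcal Oy+\mathcal Ou\subset\Lambda^\vee$ of rank $2$ and covolume $\ll(N\beta Y^{-\varepsilon})^d$. By Minkowski's second theorem, this lattice contains $F$-independent vectors $y_1,y_2$ with $|y_1||y_2|\ll N\beta Y^{-\varepsilon}$. Since $|y_i|\gg\beta$, it follows that
$$(1+|y_1|)(1+|y_2|)\ll NY^{-\varepsilon}.$$
As $\min(\Lambda)\ge1$, there are $\ll Y^B(1+t)^{nd}$ vectors of length at most $t$ in $\Lambda^\vee$. Summing over dyadic ranges, we get $\ll Y^{2B}(NY^{-\varepsilon})^{nd}\log Y$ possible planes $Fy_1+Fy_2$. Each of them contains $\ll(N/\beta)^{2d}$ possible vectors $y$. ∎

## 4. Hecke translates and their neighbours

**4.1.** For $g\in G(\mathbb Q_\ell)$, let $H_g\subset H$ be the $\mathbb Z$-lattice that equals $gH_{\mathbb Z,\ell}$ at $\ell$ and $H_{\mathbb Z}$ elsewhere. It defines a principally polarized abelian variety $A_g$ over $\bar{\mathbb Q}$, with a quasi-isogeny to $A$. Let $\|g\|$ be the least power of $\ell$ that clears the denominators of this quasi-isogeny and of its inverse. The conjugate of $A_g$ under $\sigma\in\operatorname{Gal}(\bar{\mathbb Q}/K)$ is $A_{\sigma g}$, where $\sigma g=\rho(\sigma)g\rho(\sigma)^{-1}$.

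Put $W_g=gW_{\mathcal O,\ell}$ and $M_g=V_\ell\cap W_g$. Let $L_g\subset L$ be the lattice that equals $L_\ell\cap W_g$ at $\ell$ and $L\cap W_{\mathcal O}$ elsewhere. For $g=1$ we obtain fixed lattices $M_1$ and $L_1$. For a lattice $M\subset M_1$ and $\beta>0$, define
$$\Sigma(M,\beta)=\{g\in G(\mathbb Q_\ell):\ M\subset M_g\subset M_1,\ \min(L_g^\vee)\ge\beta\}.$$
Since $L_{\sigma g}=L_g$, we have $\sigma\Sigma(M,\beta)=\Sigma(\rho(\sigma)M,\beta)$.

Let $\Gamma\subset G(\mathbb Q)$ be the stabilizer of $H_{\mathbb Z}[1/\ell]$. Let $\Gamma_Z\subset\Gamma\cap Z(\mathbb Q)$ be the stabilizer of $L_1[1/\ell]$. Left multiplication by $\Gamma_Z$ preserves each $\Sigma(M,\beta)$.

**4.2 Lemma.** *Let $N$ be a power of $\ell$. The lattices $H_g$ with $M_g\supset NM_1$ form $\ll N^{5rd^2k}$ orbits under $\Gamma_Z$. After multiplication by an element of $\Gamma_Z$, each such $g$ satisfies $\|g\|\ll N^C$.*

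*Proof.* As $W_g$ is self-dual, the discriminant groups of $M_g$ and $L_{g,\ell}$ have the same order, which is $\ll N^{2rd}$. So $L_{g,\ell}$ has index $\ll N^{rd}$ in a maximal lattice of $L_\ell$.

Maximal lattices are isometric ([OM], 91:2). The image of $Z(\mathbb Q_\ell)$ in the orthogonal group has finite index, and $\Gamma_Z$ is cocompact in $Z(\mathbb Q_\ell)$. Modulo $\Gamma_Z$, the maximal lattice thus belongs to a fixed finite set. Further, $NM_1\oplus L_{g,\ell}$ has index $\ll N^{2rd}$ in $W_g$.

A $\mathbb Z_\ell$-lattice of rank $n$ has at most $2t^n$ sublattices of index at most $t$, and likewise for overlattices. This leaves $\ll N^{rd\cdot kd}N^{2rd\cdot2kd}$ possibilities for $W_g$. Each lies between $C^{-1}N^{-C}W_1$ and $CN^CW_1$, for a suitable integer $C$.

The morphism $\operatorname{Spin}\to\operatorname{SO}$ is finite. This gives the bound on $\|g\|$. It also shows that the stabilizer of $W_1$ is compact, so that each $W_g$ arises from boundedly many $H_g$. ∎

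**4.3.** Let $u$ be one of $v$ and $v'$. Put $U=Fu\oplus L$ and $J=\operatorname{Res}_{F/\mathbb Q}\operatorname{Spin}(U)\subset G$. Let
$$\mathcal S=\{z\in U\otimes_{\mathbb Q}\mathbb R:\ q(z)=q(u)\}=J(\mathbb R)/Z(\mathbb R),$$
a product of $d$ spheres. Given an integer $j_1\geq1$ and $0<\varepsilon\le1$, we assume that $k$ is large in terms of $F$, $r$, $j_1$ and $\varepsilon$.

**4.4 Proposition.** *Let $N\le Y^{j_1}$ be a power of $Y$, let $\delta\le Y^{-1}$ satisfy $N\delta^{d+2}\ge Y^\kappa$, and let $Y^{-1}\le\beta\le1$. Let $M$ be a lattice with $Y^{j_1}M_1\subset M\subset M_1$ and $b(M,u)=N\mathcal O_\ell$. Suppose that $g$ satisfies*
$$M\cap u^\perp\subset M_g\subset M_1,\qquad\min(L_g^\vee)\ge\beta.$$
*Then every point of $\mathcal S$ outside a set of measure $O(1/Y)$ lies within $O(\delta)$ of a point $\gamma^{-1}u$ such that $\gamma\in\Gamma\cap J(\mathbb Q)$ and $\gamma g\in\Sigma(M,\beta Y^{-\varepsilon})$.*

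*Proof.* *The lattice.* Let $U_g\subset U$ be equal to $U_\ell\cap W_g$ at $\ell$ and to $\mathcal Ou\oplus L_1$ elsewhere. Put $M^0=M_g\cap u^\perp$. Then $M^0$ and $U_{g,\ell}$ are orthogonal complements in the self-dual lattice $W_g$. Hence $W_g$ projects onto both their duals, and their discriminant groups are isomorphic. In particular $[U_g^\vee:U_g]\ll Y^{2rdj_1}$.

A vector of $U_g^\vee$ projects into $L_g^\vee$. If this projection is zero, the vector lies in $Fu$, and at $\ell$ it is the projection of an element of $M_g\subset M_1$. It then lies in a fixed lattice. Thus $\min(U_g^\vee)\gg\beta$.

*From vectors to group elements.* Let $\mathcal K\subset J(\mathbb A_f^\ell)$ be the stabilizer of $H_{\mathbb Z}$ and $\mathcal Ou\oplus L_1$ away from $\ell$. By Lang's theorem and Hensel's lemma, $\mathcal Ku$ is open in the adelic quadric. So there is a fixed integer $m_0$, prime to $\ell$, with the following property: if $z\in U$ has $q(z)=q(u)$, and $z\equiv u\pmod{m_0U_g}$ away from $\ell$, then $z\in\mathcal Ku$.

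For such a $z$ there is a $\gamma\in J(\mathbb Q)\cap\mathcal K$ with $\gamma z=u$. Indeed, Witt's theorem gives an element of $\operatorname{SO}(U)(F)$ that carries $z$ to $u$. Its spinor norm is totally positive, so it can be corrected by an element of $\operatorname{SO}(L)(F)$ ([OM], 101:8). Strong approximation for $Z$, which is isotropic at $\ell$, then moves a lift into $\mathcal K$.

*The coset.* Put $t=N/2q(u)$. Choose $x_0\in M$ with $b(x_0,u)=N$. Then $M=(M\cap u^\perp)\oplus\mathcal O_\ell x_0$, and $x_0=x'+tu$ with $x'\perp u$. Since $M_1$ is integral, $x'\in(M^0)^\vee$. Hence $x'+\mu_\ell\in W_g$ for some $\mu_\ell\in U_{g,\ell}^\vee$.

The discriminant group of $U_{g,\ell}$ needs at most $r-1$ generators, which is less than the rank. After changing $\mu_\ell$ by an element of $U_{g,\ell}$, we may therefore assume that $b(\mu_\ell,u_0)$ is a unit for some $u_0\in U_{g,\ell}$. Put
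$$\Lambda=\{y\in U_g:\ b(y,u_0)\in\ell\mathcal O_\ell\},\qquad m=t^2q(u).$$
Choose $\mu\in U_g^\vee$ congruent to $\mu_\ell$ modulo $\ell U_{g,\ell}$, and congruent to $tu$ modulo $m_0U_g$ away from $\ell$.

The hypotheses of 3.1 and 3.2 hold, with $n=k+1$ and $B=2rdj_1+1$. At $\ell$ we have $q(\mu)\equiv-q(x')\equiv m$, because $q(x'+\mu)$ and $q(x_0)$ are integral. Away from $\ell$ we use that $q(tu)=m$ and that $b(tu,u)=N$ is a unit.

Let $y\in\mu+m_0\Lambda$ satisfy $q(y)=m$. Take $\gamma$ as above for $z=y/t$. Then $\gamma^{-1}$ fixes $M^0$, and $\gamma^{-1}x_0=x'+y$ lies in $W_g$. Since $b(y,u_0)$ is a unit, $y$ generates $F_\ell y\cap U^\vee_{g,\ell}$. It follows that $M_{\gamma g}=M^0\oplus\mathcal O_\ell x_0$, which lies between $M$ and $M_1$. Moreover $L_{\gamma g}=\gamma(U_g\cap y^\perp)$. Hence $\gamma g\in\Sigma(M,\beta Y^{-\varepsilon})$, unless $y$ is one of the exceptional vectors of Lemma 3.3 for $U_g$.

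*The count.* Consider the points of $\mathcal S$ that are not within $C\delta$ of any non-exceptional $y/t$. Choose a maximal $3C\delta$-separated subset of them. By Proposition 3.2, each of its members accounts for at least $Y^{-3dB}(\delta N)^{nd}$ exceptional vectors, and no vector is counted twice. So it has at most $Y^{10dB-\varepsilon nd}\delta^{-nd}$ members. As $\dim\mathcal S=(n-1)d$, the points in question have measure $\ll Y^{11dB-\varepsilon nd}$. This is $O(1/Y)$ for large $k$. ∎

## 5. Modular forms and their jets

**5.1.** Let $\mathcal A$ be the stack over $\mathbb Z$ of principally polarized abelian varieties of dimension $\dim A$, and let $\bar{\mathcal A}$ be a smooth toroidal compactification. Let $\mathcal H$ be the first de Rham homology, $\mathcal F\subset\mathcal H$ its Hodge subbundle, and $\mathcal L=\det\mathcal F\subset\bigwedge^{\dim A}\mathcal H$. We use the following standard facts; see [FC], Chapters III–VI, and [MP], Section 1.

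1. These bundles have canonical extensions to $\bar{\mathcal A}$. The Gauss–Manin connection has logarithmic poles, and Kodaira–Spencer is an isomorphism $\operatorname{Sym}^2\mathcal F\cong\Omega^1(\log)$.
2. For a semistable abelian variety over a number field, the canonical extension defines a lattice in $H_1^{\rm dR}$. This lattice is functorial for homomorphisms.
3. The Hodge metric has logarithmic growth at the boundary, and $\mathcal L$ is ample on the minimal compactification.

By a *form of weight $w$* we mean a section over $\bar{\mathcal A}$ of
$$\mathcal L^w\otimes\bigoplus_{i\le w}\operatorname{Sym}^i\bigl((\operatorname{End}\mathcal H)^\vee\bigr)$$
that vanishes along the boundary. By (3), a form has bounded Hodge norm.

Let $\mathfrak H$ be the Siegel space of $(H,\psi)$, and let $x\in\mathfrak H$ be the point of $A$. A form $f$ and a lattice $H_g$ give a function $f_g(y,\xi)$ on $\mathfrak H\times\operatorname{End}(H_{\mathbb C})$. It is holomorphic in $y$, polynomial in $\xi$, and takes values in the line $\mathcal L_y^w$. For $\gamma\in\Gamma$ we have
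$$f_{\gamma g}(\gamma y,\gamma\xi)=\gamma f_g(y,\xi).\tag{5.1.1}$$
We trivialize $\mathcal L$ near $x$ by a $K$-rational linear form on $\bigwedge^{\dim A}H_1^{\rm dR}(A)$. Near $x$ we thus regard $f_g$ as scalar-valued.

**5.2.** Let $\mathcal D=G(\mathbb R)x\subset\mathfrak H$. This is a complex submanifold of dimension $e=d(k+r-2)\le2dk$. The group $Z(\mathbb R)$ fixes both $x$ and $\eta$. Let $Q$ be the orbit of $\eta$ under $J(\mathbb C)$, where $J$ is formed with $u=v'$. Explicitly,
$$Q=\Bigl\{\eta+\frac{b(\eta,v')}{b(v',v')}(z-v'):\ z\in(Fv'\oplus L)\otimes_{F,\lambda}\mathbb C,\ q(z)=q(v')\Bigr\}.$$
Since $b(\eta,v')\ne0$, this is a smooth quadric of dimension $k$.

There are forms $f^0,\dots,f^{e+k}$ of a common weight such that $f^0$ is independent of $\xi$ and non-zero at $A$, and such that
$$\Theta=(f^1_1/f^0_1,\dots,f_1^{e+k}/f^0_1)$$
is a finite holomorphic map on the germ of $\mathcal D\times Q$ at $(x,\eta)$.

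To see this, take a cusp form over $\mathbb Q$ that does not vanish at $A$. Over its non-vanishing locus, the coarse space of the total space of $\operatorname{End}\mathcal H$ is affine, and our germ maps finitely to it. Compose with a general rational linear projection to affine $(e+k)$-space. Then clear denominators by an integer and a power of the cusp form.

**5.3.** Let $P$ be a homogeneous polynomial of degree $D$ with integer coefficients, and put $f=P(f^0,\dots,f^{e+k})$. Define $\operatorname{ord}(g)$ to be the order of vanishing at $x$ of the function $f_g(\cdot,\eta)$ on $\mathcal D$. By (5.1.1), it is invariant under $\Gamma_Z$.

The Lie algebra of $G$ is a sub-Hodge structure of $\operatorname{End}H$, so it has a de Rham form. After enlarging $K$, choose $K$-rational elements $\xi_1,\dots,\xi_e$ of this form whose vector fields give a basis of $T_x\mathcal D$. For a multi-index $I$, put
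$$c_I(g)=(\xi_1^{I_1}\cdots\xi_e^{I_e}f_g)(x,\eta),$$
where we differentiate in the first variable only. Then $\operatorname{ord}(g)\ge t$ if and only if $c_I(g)=0$ for all $|I|<t$. We write $\|P\|$ for the largest absolute value of a coefficient of $P$.

**5.4 Lemma.** *Suppose that $D,|I|\le T\le Y^C$, that $\|g\|\le Y^C$, and that $\log\|P\|\ll T\log Y$.*

(i) *The number $c_I(g)$ is algebraic, and $\sigma c_I(g)=c_I(\sigma g)$ for $\sigma\in\operatorname{Gal}(\bar{\mathbb Q}/K)$.*

(ii) *Its denominator and all its complex conjugates are bounded by $Y^{O(T)}$.*

(iii) *The function $\xi^If_g$ is bounded by $Y^{O(T)}$ on a fixed neighbourhood of $(x,\eta)$.*

*Proof.* Kodaira–Spencer gives a map from $\mathfrak{sp}(\mathcal H)$ to the logarithmic tangent bundle of $\bar{\mathcal A}$. Together with the connection, it gives an operator
$$\partial\colon\mathcal T\to\mathcal T\otimes\mathfrak{sp}(\mathcal H)^\vee$$
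over $\mathbb Z$, for every tensor construction $\mathcal T$ on $\mathcal H$. In the Betti trivialization, $(\partial f)(\xi_i)$ is the derivative of $f$ along the vector field of $\xi_i$.

So $c_I(g)$ is obtained by evaluating the integral section $\partial^{|I|}f$ at $A_g$, transporting the value to $A$, and contracting it with $O(T)$ fixed $K$-rational tensors. This proves (i). By 5.1(2), the de Rham lattices of $A_g$ and $A$ differ by a factor of at most $\|g\|$. This bounds the denominator.

The forms $f^i$ have bounded Hodge norm. So the functions $f^i_g$ are bounded near $(x,\eta)$, uniformly in $g$, and Cauchy's inequalities give (iii). The same argument applies to each of the finitely many conjugates of $A$ and of the fixed tensors. This bounds all conjugates of $c_I(g)$. ∎

## 6. Proof of Theorem 1.2

**6.1.** With $\kappa$ as in Proposition 3.2, define in this order
$$a_0=dr^2+1,\qquad j_0=\kappa+(d+2)a_0,\qquad a_1=5rd^2j_0+2d+1,$$
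$$j_1=\kappa+(d+2)(a_1+2)+1,\qquad\varepsilon=1/(rj_1+2).$$
These numbers depend only on $d$ and $r$. Now choose $k$ as in 4.3, and then the data of 1.4, 5.2, 5.3 and 1.5. Finally let $Y$ be large, and put
$$D=Y^{a_1},\qquad T=YD.$$

For $\nu\in\mathbb Z^s$ with $j_0\le\nu_i\le j_1$, let
$$M(\nu)=\{y\in M_1:\ b(y,v_i)\in Y^{\nu_i}\mathcal O_\ell\ \text{ for } i=1,\dots,s\}.$$
The $v_i$ lie in $M_1$ and are linearly independent. Hence $M(\nu)\supset Y^{\max\nu_i}M_1$ and $b(M(\nu),v_i)=Y^{\nu_i}\mathcal O_\ell$.

Pass from $(j_0,\dots,j_0)$ to $(j_1,\dots,j_1)$ by raising the coordinates by $1$ in cyclic order. This gives a chain $M^{(0)}\supset\dots\supset M^{(p)}$, with $p\le rj_1$. Put
$$\Sigma_h=\Sigma\bigl(M^{(h)},Y^{-1+h\varepsilon}\bigr).$$

**6.2 Lemma.** *There is a non-zero $P$ of degree $D$, with $\log\|P\|\ll T\log Y$, such that $\operatorname{ord}\ge T$ on $\Sigma_0$.*

*Proof.* There are $\gg D^{e+k}$ unknown coefficients. Consider the linear forms $c_I(g)$ in these unknowns, for $|I|<T$ and $M_g\supset Y^{j_0}M_1$. Their span is stable under $\operatorname{Gal}(\bar{\mathbb Q}/K)$. By Lemma 4.2, it is spanned by those forms for which $\|g\|\le Y^C$, and its dimension is
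$$\ll Y^{5rd^2j_0k}\,T^e\le Y^{-k}D^{e+k}.$$
The sum of its $[K:\mathbb Q]$ conjugates is defined over $\mathbb Q$. It has dimension less than half the number of unknowns. By Lemma 5.4, it has a basis of linear forms of logarithmic height $O(T\log Y)$.

A subspace and its annihilator have the same height, and this is at most the sum of the logarithmic heights of a basis. Siegel's lemma [BV] now gives $P$. ∎

**6.3 Proposition.** *For $0\le h\le p$ we have $\operatorname{ord}\ge2^{-h}T$ on $\Sigma_h$.*

*Proof.* Assume this for some $h<p$, and let $\nu_i$ be the coordinate that is raised next. The function $\operatorname{ord}$ is Galois invariant. After conjugating $M^{(h)}$ and $M^{(h+1)}$, we may therefore assume that $v_i=v$. Then $M^{(h)}\cap v^\perp\subset M^{(h+1)}$.

Let $g\in\Sigma_{h+1}$ and $|I|<2^{-h-1}T$. By Lemma 4.2 we may assume that $\|g\|\le Y^C$. Take $u=v$ in 4.3. Near $v$, choose a real-analytic section $z\mapsto\iota(z)$ of $J(\mathbb R)\to\mathcal S$ with $\iota(v)=1$. The function
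$$\Phi(z)=(\xi^If_g)(\iota(z)x,\eta)$$
extends holomorphically to a fixed complex neighbourhood of $v$, on which it is bounded by $Y^{O(T)}$.

Apply Proposition 4.4 with $M=M^{(h)}$, $\beta=Y^{-1+(h+1)\varepsilon}$ and $\delta=Y^{-a_0}$. Let $z=\gamma^{-1}v$ be one of the points it provides, lying near $v$. Then $\gamma g\in\Sigma_h$. Since $\gamma^{-1}\in\iota(z)Z(\mathbb R)$, we have $\gamma^{-1}x=\iota(z)x$. Since $\eta$ is orthogonal to both $v$ and $L$, we have $\gamma^{-1}\eta=\eta$.

By (5.1.1) and the induction hypothesis, $f_g(\cdot,\eta)$ therefore vanishes on $\mathcal D$ to order at least $2^{-h}T$ at $\iota(z)x$. So $\Phi$ vanishes at $z$ to order at least $2^{-h-1}T$. Lemma 2.1 gives
$$\log|c_I(g)|=\log|\Phi(v)|\le O(T\log Y)-cTY^{a_0}.\tag{6.3.1}$$

The same bound holds for $\sigma c_I(g)=c_I(\sigma g)$ whenever $\sigma$ stabilizes $M^{(h+1)}$. The coordinates of each $\nu$ in our chain differ by at most $1$. So it is enough that $\sigma$ preserves $\bigoplus\mathcal O_\ell v_j$ and acts trivially on it modulo $Y$. These $\sigma$ form a subgroup of index $\ll Y^{dr^2}$. Thus (6.3.1) holds for a proportion $\gg Y^{-dr^2}$ of the conjugates of $c_I(g)$ over $\mathbb Q$.

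If $c_I(g)$ were non-zero, the product formula and Lemma 5.4(ii) would give $TY^{a_0-dr^2}\ll T\log Y$. This is false for large $Y$, as $a_0-dr^2=1$. ∎

**6.4.** We now take $u=v'$ in 4.3, and a corresponding section $\iota$. Apply Proposition 4.4 with
$$g=1,\qquad\beta=Y^{-\varepsilon},\qquad N=Y^{j_1-1},\qquad\delta=(YT)^{-1},$$
and with $M=\{y\in M_1:\ b(y,v')\in N\mathcal O_\ell\}$. Because $v'\in V'$, we have $Yv'\in\bigoplus\mathcal O_\ell v_i$ for large $Y$. Hence $M\supset M^{(p)}$, and so $\Sigma(M,Y^{-2\varepsilon})\subset\Sigma_p$. By Proposition 6.3, every resulting $\gamma$ has $\operatorname{ord}(\gamma)\ge T_1$, where $T_1=2^{-p}T$.

Let $t\mapsto y(t)$ be a holomorphic chart of $\mathcal D$ with $y(0)=x$, and expand
$$\Psi(t,z)=f_1\bigl(\iota(z)y(t),\,\iota(z)\eta\bigr)=\sum_I\Psi_I(z)\,t^I.$$
This function is bounded by $Y^{O(T)}$ on a fixed complex neighbourhood of $(0,v')$. By (5.1.1), each $\Psi_I$ with $|I|<T_1$ vanishes at the points $z=\gamma^{-1}v'$. Lemma 2.1, for simple zeros, shows that these $\Psi_I$ are bounded by $\exp(-cYT)$ on a fixed complex neighbourhood of $v'$.

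Put $\varrho=\exp(-\sqrt Y)$. We estimate the remaining terms by Cauchy's inequalities. For $|t|\le\varrho$ and $z$ in that neighbourhood, we get
$$|\Psi(t,z)|\le Y^{O(T)}\bigl(\exp(-cYT)+\varrho^{T_1}\bigr)\le\exp(-cT\sqrt Y).$$

The map $(t,z)\mapsto(\iota(z)y(t),\iota(z)\eta)$ is a submersion onto the germ of $\mathcal D\times Q$. The finite map $\Theta$ is open and satisfies a Łojasiewicz inequality. So the image under $\Theta$ of the region just considered contains a polydisc of radius $c\varrho^C$ about the fixed point $\Theta(x,\eta)$.

On this polydisc the polynomial $P(1,\cdot)$ is bounded by $C^D\exp(-cT\sqrt Y)$. Hence
$$\log\|P\|\le CD\sqrt Y-cT\sqrt Y.$$
Since $T=YD$, the right side is negative for large $Y$. But $P$ is a non-zero polynomial with integer coefficients. This contradiction proves Theorem 1.2. ∎

## 7. Applications to varieties with $h^{2,0}=1$ and to modular functions

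**7.1.** Let $X$ be as in the Main Theorem. After a Tate twist and the choice of a polarization, $T_X$ is a Hodge structure of K3 type over $\mathbb Q$. We show that it is arithmetic. For K3 surfaces this is in [D1] and [A1].

In general, Moonen constructs an abelian motive $\mathbf N$ in the tensor category generated by $\mathbf H^2(X)(1)$, on which the Mumford–Tate group acts with central kernel. In his three cases one takes, respectively,
$$\operatorname{Nm}C^+(\mathbf V),\qquad\underline{\operatorname{End}}(\mathbf V),\qquad\operatorname{Nm}(\mathbf V),$$
all formed over the generic endomorphism field; see [Mo], 6.10, 7.4 and 8.5.

Hodge classes on abelian motives are motivated [A2]. So the adjoint Mumford–Tate Lie algebra, with its bracket, underlies an abelian motive $\mathbf m$. This motive lies in the category generated by $\mathbf N$, and is therefore defined over $\bar{\mathbb Q}$. It is also the adjoint motive of $A_{T_X}$.

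All conjugates of $A_{T_X}$ under $\operatorname{Aut}(\mathbb C/\bar{\mathbb Q})$ thus have the same adjoint Lie algebra with Hodge structure. Only countably many abelian varieties share such a datum. Indeed, there are countably many Mumford–Tate groups, and countably many Hodge cocharacters of their abelianizations. Hence $A_{T_X}$ has countably many conjugates, and it is defined over $\bar{\mathbb Q}$.

**7.2.** *Proof of the Main Theorem.* Let $F\subset\mathbb R$ be a totally real number field, let $\lambda$ be the inclusion, and put $V=T_X\otimes F$. Then $V$ is arithmetic, since $A_V$ is isogenous to a power of $A_{T_X}$. Up to a scalar, the period map $V\to\mathbb C$ is $b(\eta,\cdot)$, where $\eta\in V_{{\rm dR},\lambda}$ has type $(1,-1)$. By Theorem 1.2(i), its kernel is a sub-Hodge structure.

The period map is non-zero and factors through $T_X\otimes_E(E\cdot F)$. This Hodge structure is irreducible over $F$, because its $F$-linear endomorphisms form the field $E\cdot F$. So the period map is injective on it. As $F$ was arbitrary, the theorem follows. ∎

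For example, let $(\tau_{ij})$ be a period matrix of a principally polarized abelian surface over $\bar{\mathbb Q}$ with endomorphism ring $\mathbb Z$. Then $1,\tau_{11},\tau_{12},\tau_{22},\det(\tau_{ij})$ are linearly independent over $\mathbb Q^{\rm tr}$.

**7.3 Corollary.** *Let $A_1$ and $A_2$ be abelian varieties of dimension $d$ over $\bar{\mathbb Q}$ with real multiplication by $F$, not both of CM type. Let $u\colon H_1(A_1,\mathbb Q)\to H_1(A_2,\mathbb Q)$ be a non-zero $F$-linear map that respects the complex structures at one real place $\lambda$ of $F$. Then $u$ is a quasi-isogeny.*

*Proof.* Let $V=\operatorname{Hom}_F(H_1(A_1),H_1(A_2))$, with $q=\det$ taken with respect to polarizations. Then $C(V)=\operatorname{End}_FH_1(A_1\times A_2)$. So $A_V$ is isogenous to $(A_1\times A_2)^4$, and $V$ is arithmetic.

By Theorem 1.2(i), the sub-Hodge structure $V'$ generated by $u$ has type $(0,0)$ at $\lambda$. Hence $\dim_FV'\le2$. If the dimension were $2$, the Mumford–Tate group would preserve two orthogonal planes. It would then be a torus, contrary to our assumption. So $V'=Fu$, and $u$ is a Hodge class. It is invertible because $q$ is definite on Hodge classes. ∎

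**7.4 Corollary.** (i) *Suppose that $j(\tau)$ is algebraic and that $\tau$ is not imaginary quadratic. Let $g\in\operatorname{GL}_2(\mathbb Q^{\rm tr})$ have positive determinant. Then $j(g\tau)$ is transcendental, unless $g$ is a scalar multiple of a rational matrix.*

(ii) *If $\operatorname{Re}\tau$ is totally real algebraic and irrational, then $j(\tau)$ is transcendental.*

*Proof.* (i) Let $F$ contain the entries of $g$, and suppose that $j(g\tau)$ is algebraic. Let $C_1$ and $C_2$ be the elliptic curves with periods $\tau$ and $g\tau$. Apply Corollary 7.3 to the abelian varieties $C_i\otimes\mathcal O$ and the map given by $g$. We find that $g$ lies in $\operatorname{Hom}(C_1,C_2)\otimes F$. As $C_1$ has no complex multiplication, this space is spanned by one rational matrix.

(ii) If $j(\tau)$ is algebraic, then so is $\overline{j(\tau)}=j(\tau-2\operatorname{Re}\tau)$. This contradicts (i). ∎

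**7.5 Corollary.** *Let $\Lambda\subset\mathbb C$ be a lattice without complex multiplication whose invariants $g_2$ and $g_3$ are algebraic. Then*
$$G_2^*(\Lambda)=\lim_{s\to0^+}\sum_{0\ne z\in\Lambda}z^{-2}|z|^{-s}$$
*is transcendental.*

*Proof.* Let $C_1=\mathbb C/\Lambda$, and let $C_2$ be the complex conjugate curve. The quasi-period of $z\in\Lambda$ is $G_2^*(\Lambda)z+\pi\bar z/\operatorname{covol}(\Lambda)$. So the class $\theta$ of $(\wp(z)+G_2^*(\Lambda))\,dz$ spans $H^{0,1}(C_1)$. If $G_2^*(\Lambda)$ is algebraic, then $\theta$ is defined over $\bar{\mathbb Q}$.

Take $F=\mathbb Q$ and $V=\operatorname{Hom}(H_1(C_1),H_1(C_2))$. Let $\omega_2$ be a non-zero regular differential on $C_2$ over $\bar{\mathbb Q}$. Then $u\mapsto u^*\omega_2\cup\theta$ is a $\bar{\mathbb Q}$-linear form on $V_{\rm dR}$, given by a tensor of rank one. It vanishes on the map $v$ induced by complex conjugation $C_1(\mathbb C)\to C_2(\mathbb C)$. By Theorem 1.2(i), it vanishes on $V'$.

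If the two curves are not isogenous, then $V$ is irreducible and $V'=V$, which is absurd. Otherwise, identify $V$ with $\operatorname{End}H_1(C_1)$. As $v$ is antiholomorphic, it is not a scalar, so $V'$ contains $\mathfrak{sl}_2$. But the only linear forms that vanish on $\mathfrak{sl}_2$ are multiples of the trace, which has rank two. ∎
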